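\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,stmaryrd}
\usepackage[margin=2.2cm]{geometry}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Qm}{\mathbb Q}
\newcommand{\A}{\mathsf A}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Wc}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dBL}{\mathrm d_{\mathrm{BL}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\set}[1]{\llbracket #1\rrbracket}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

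\title[Correlation estimates to all orders at arbitrary coupling]{Uniform-in-time correlation estimates to all orders\\for Brownian particles at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ Brownian particles with bounded mean-field forces and quadratic confinement, with or without inertia. We determine when their correlation functions satisfy $\|G^{m,N}_t\|\le C^m(m-1)!\,N^{1-m}$, in a norm stronger than total variation, for all $2\le m\le N$ and $t\ge0$. Such bounds were known only for weak interactions. For forces deriving from a potential, and initial laws with a moment of some positive order, they hold if and only if the free energy has a unique minimizer, this minimizer is nondegenerate, and the mean-field solution converges to it. In particular, the bound for $m=2$ implies all the others. For general forces and initial laws, we give a criterion in terms of linear stability and concentration. The factorial cannot be improved. The proof combines a linear estimate that is uniform in the number of variables, a truncation of the cumulant hierarchy at an order proportional to $N$, and Szeg\H o's composition theorem.
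\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Let $N$ particles $Z^i=(X^i,V^i)$ in $\X=\R^d\times\R^d$ follow the Langevin dynamics
\begin{equation}\label{eq:Lang}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\tfrac1N\sum_{j\ne i}K(Z^i_t,Z^j_t)\,dt-\tfrac\beta2V^i_t\,dt-aX^i_t\,dt+dB^i_t,
\end{equation}
where $a,\beta>0$, the $B^i$ are independent Brownian motions, and $K:\X^2\to\R^d$ is bounded and Borel. We treat at the same time the overdamped dynamics on $\X=\R^d$,
\begin{equation}\label{eq:over}
dZ^i_t=\tfrac1N\sum_{j\ne i}K(Z^i_t,Z^j_t)\,dt-aZ^i_t\,dt+dB^i_t,
\end{equation}
for which we set $z=x$ and $\beta=2$. By the \emph{gradient case} we mean
\[K(z,z')=-\kappa\nabla W(x-x'),\qquad\kappa\ge0,\qquad\text{$W$ even, bounded and Lipschitz.}\]
The initial data are i.i.d.\ with law $\mu_\circ$. As $N\uparrow\infty$, the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{Z^i_t}$ approaches the solution $\mu_t$ of the mean-field equation, that is, the law of a single particle driven by the force $K*\mu_t:=\int K(\cdot,z')\mu_t(dz')$. Corrections to this limit are encoded in the correlation functions
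\[G^{m,N}_t:=\sum_{\pi\vdash\set m}(-1)^{\sharp\pi-1}(\sharp\pi-1)!\prod_{A\in\pi}F^{\sharp A,N}_t(z_A),\]
where $F^{m,N}_t$ is the law of $(Z^1_t,\ldots,Z^m_t)$ and $\pi$ runs over partitions of $\set m=\{1,\ldots,m\}$. Their expected size is $N^{1-m}$.

On bounded time intervals, this size was obtained by Duerinckx~\cite{D21} for smooth noiseless systems, and by Hess-Childs and Rowan~\cite{HR} for diffusions with bounded forces. Duerinckx and Jabin~\cite{DJ} gave a shorter proof in the kinetic setting, with a constant $(Ce^{Ct})^{C^m}$, and weaker estimates for singular forces. The first uniform-in-time result is due to Bernou and Duerinckx~\cite[Theorem~1.1]{BD1}. In the gradient case with $W$ smooth, and for $\mu_\circ$ with a stretched exponential moment, they prove
\begin{equation}\label{eq:BD}
\sup_{t\ge0}\|G^{m,N}_t\|_{W^{-\ell_m,1}}\le C_mN^{1-m}\qquad\text{provided that $\kappa\le\kappa_m$}.
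\end{equation}
Xie~\cite{Xie} then obtained $L^2$ bounds with a constant of factorial size, for overdamped particles on the torus with bounded forces. These were extended to the Langevin dynamics in~\cite[Proposition~1.1]{BD2}, in the form $(Cm)^mN^{1-m}$. Both works require an initial density in a (weighted) $L^2$ space, and a coupling below a threshold that depends on its norm. To our knowledge, smallness has been removed only for fixed $m$, in negative Sobolev norms, for smooth divergence-free or $H$-stable overdamped interactions on the torus; see~\cite[Section~1.3]{BD1} and~\cite{BD2}, which build on~\cite{DT}.

Some restriction is needed, since phase transitions obstruct uniform propagation of chaos~\cite{DGPS}. At equilibrium, the role of nondegenerate minimizers of the free energy is classical~\cite{BZ}; see~\cite{RW} for sharp estimates on marginals, and~\cite{LL} for their dynamical counterpart under smallness conditions. Our aim is to find the exact range of validity of the uniform-in-time correlation estimates, and to prove them in that whole range with the optimal dependence on both $N$ and $m$.

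\subsection{Main results}
For a signed measure $h$ on $\X^m$, let $\|h\|_{2,t}$ be the norm in $L^2(\mu_t^{\otimes m})$ of the density $dh/d\mu_t^{\otimes m}$, or $+\infty$ if there is no density. This norm, used for chaos estimates in~\cite{HR}, dominates the total variation and hence the norm in~\eqref{eq:BD}. The estimate that we study is the following: there is $C<\infty$ such that for all $2\le m\le N$ and $t\ge0$,
\begin{equation}\label{eq:E}\tag{E}
\|G^{m,N}_t\|_{2,t}\le C^m(m-1)!\,N^{1-m},\qquad\|F^{1,N}_t-\mu_t\|_{2,t}\le CN^{-1}.
\end{equation}
Let $\gamma$ be the invariant Gaussian law of one particle when $K=0$, and let $\Hc$ denote relative entropy. In the gradient case, the free energy is
\[\Fc(\nu):=\Hc(\nu|\gamma)+\Wc(\nu),\qquad\Wc(\nu):=\tfrac{\beta\kappa}2\iint W(x-x')\,\nu(dz)\nu(dz').\]
It has minimizers, and they solve the Gibbs equation $M\propto e^{-\beta\kappa W*M}\gamma$. A solution $M$ is called \emph{nondegenerate} if $\int h^2dM+2\Wc(hM)>0$ for all nonzero $h\in L^2(M)$ with $\int h\,dM=0$.

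\begin{theor}[Exact range of higher-order propagation of chaos]\label{th:main}
Consider~\eqref{eq:Lang} or~\eqref{eq:over} in the gradient case, with any $\kappa\ge0$. Assume that $\int|z|^p\mu_\circ(dz)<\infty$ for some $p>0$. The following are equivalent:
\begin{enumerate}[(i)]
\item the estimate~\eqref{eq:E} holds;
\item $\sup_{N\ge2}\sup_{t\ge0}N\|G^{2,N}_t\|_{\TV}<\infty$;
\item $\Fc$ has a unique minimizer $M$, it is nondegenerate, and $\mu_t\to M$ weakly as $t\uparrow\infty$.
\end{enumerate}
\end{theor}

Condition~(iii) allows other steady states, including metastable ones. The theorem is deduced from a criterion that requires neither a potential nor moments. Write $D=\nabla_v$ for~\eqref{eq:Lang} and $D=\nabla_x$ for~\eqref{eq:over}. Let $U_{s,t}$ be the backward propagator, acting on test functions, of the mean-field equation linearized along $(\mu_t)_t$; see Section~\ref{sec:mild}. Let $\dBL$ be the bounded Lipschitz distance. We introduce two conditions.
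\begin{enumerate}
\item[(S)] \emph{Linear stability:} there is $C$ such that $\int_0^t\|DU_{s,t}\phi\|^2_{L^2(\mu_s)}ds\le C\|\phi\|_\infty^2$ for all $t\ge0$ and all bounded Borel $\phi$.
\item[(C)] \emph{Concentration:} for each $\delta>0$ there are $c,C>0$ such that $\Pm[\dBL(\mu^N_t,\mu_t)>\delta]\le Ce^{-cN}$ for all $N$ and $t$.
\end{enumerate}
The integral in~(S) is the Brownian part of the variance of the limiting Gaussian fluctuations, cf.~\cite[Section~5.1]{BD1}. No quantitative dependence on $\delta$ is required in~(C).

\begin{theor}[General forces]\label{th:gen}
For every bounded Borel $K$ and every probability measure $\mu_\circ$, the estimate~\eqref{eq:E} holds if and only if \emph{(S)} and \emph{(C)} hold.
\end{theor}

\begin{cor}[Arbitrary initial laws]\label{cor:all}
The estimate~\eqref{eq:E} holds for every probability measure $\mu_\circ$ in each of the following cases:
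\begin{enumerate}[(a)]
\item $\|K\|_\infty<\kappa_0$, where $\kappa_0>0$ only depends on $d,a,\beta$;
\item the gradient case, if the Gibbs equation has only one solution and it is nondegenerate. This is so for all $\kappa\ge0$ if $W$ is positive definite.
\end{enumerate}
\end{cor}

Item~(a) already contains~\eqref{eq:BD}, with a threshold independent of $m$ and $\mu_\circ$. Finally, the factorial growth in~\eqref{eq:E} is optimal.

\begin{prop}[Optimality]\label{prop:opt}
Let $W(x)=-\cos x_1$ and $0<\beta\kappa<1$. For every $\mu_\circ$, the estimate~\eqref{eq:E} holds, and
\[\limsup_{m\uparrow\infty}c_m^{1/m}>0,\qquad\text{where}\quad c_m:=\liminf_{N\uparrow\infty}\frac{N^{m-1}}{m!}\sup_{t\ge0}\|G^{m,N}_t\|_{\TV}.\]
\end{prop}

\subsection{Limitations}
The moment assumption in Theorem~\ref{th:main} is used only to derive~(C) from~(iii). We do not know whether it can be dropped when there are several steady states. The constant in~\eqref{eq:E} depends on $\mu_\circ$ and is not explicit. Theorem~\ref{th:gen} covers Lipschitz perturbations of the quadratic confinement, which can be included in $K$ up to the factor $1-1/N$. We do not treat the general convex confinements of~\cite{BD2}, the torus, or unbounded forces.

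\subsection{Strategy and plan of the paper}
We work with the factorial cumulants of the empirical measure, which play a similar role for hard spheres in~\cite{BGSS}. They obey a quadratic hierarchy, in which the linearized mean-field operator acts on each of the $m$ variables. At strong coupling this operator is not dissipative in $L^2$, so a naive tensorization loses a factor $C^m$ at each use of Duhamel's formula. In Section~\ref{sec:lin} we build norms from the linearized flow itself, for which there is no loss.

With these norms, the hierarchy truncated at order $\e N$ is solved by a fixed point, using a recursion close to that of~\cite{Xie}. This argument only involves~(S), so it cannot distinguish a stable state from a metastable one. Condition~(C) is used to show that the truncation error is exponentially small. Here we use a linear hierarchy, in the spirit of the correlation errors of~\cite{PPS} and the linear correlations of~\cite{DJ}. An exponentially small error is harmless at all orders. A lemma on zeros of polynomials then converts factorial cumulants into correlation functions.

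Section~\ref{sec:prel} collects preliminary estimates. Theorem~\ref{th:gen} is proved in Sections~\ref{sec:suff} and~\ref{sec:nec}, Theorem~\ref{th:main} and Corollary~\ref{cor:all} in Section~\ref{sec:Gibbs}, and Proposition~\ref{prop:opt} in Section~\ref{sec:opt}.

\subsection{Notation}
Constants $C,c>0$ may depend on $d,a,\beta,K,\mu_\circ$, and on parameters that have been fixed, but never on $N,m,t$. The rate $\lambda>0$ is decreased finitely many times. We write $\langle h,\phi\rangle=\int\phi\,dh$, $\|h\|_{\TV}=\sup_{|\phi|\le1}\langle h,\phi\rangle$, and
\[[\phi]:=\sup_{z,z'}\frac{|\phi(z)-\phi(z')|}{2+|z-z'|}\le\|\phi\|_\infty .\]
Test functions are bounded and Borel. For a measure $h$ in several variables, we set
\[K_{ij}h:=K(z_i,z_j)h,\qquad K_{i*}h:=\int K(z_i,z_*)\,h(\cdot,dz_*).\]
If $h^m$ is symmetric and $\sharp I=m$, then $h^I$ denotes $h^m$ in the variables $z_I$. Juxtaposition means tensor product, $\mu_{(i)}$ is $\mu$ in the variable $z_i$, and $I*:=I\cup\{*\}$.

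\section{Preliminary}\label{sec:prel}

\subsection{Mild formulation}\label{sec:mild}
In both models a particle solves $dZ=\A Z\,dt+\sigma(f_t\,dt+dB_t)$, where $\A$ is a stable matrix and $D=\sigma^T\nabla$. We call $f$ the force. All forces are bounded, so weak existence and uniqueness follow from Girsanov's theorem. We have
\begin{equation}\label{eq:OU}
Z_t=e^{t\A}Z_0+\Gamma_t+O(\|f\|_\infty),\qquad|e^{t\A}|\le Ce^{-\lambda t},
\end{equation}
where $\Gamma_t=\int_0^te^{(t-s)\A}\sigma\,dB_s$ is Gaussian with bounded covariance. Let $P_t$ be the semigroup for $f=0$. Its explicit Gaussian kernel gives
\begin{equation}\label{eq:grad}
\|DP_t\phi\|_\infty\le q(t)[\phi],\quad q(t):=Ct^{-\frac12}e^{-\lambda t},\qquad\|\nabla P_t\phi\|_\infty\le C(1+t^{-\frac32})\|\phi\|_\infty.
\end{equation}
By controllability, any $y\in\X$ can be \emph{steered to $0$ in time} $\tau\ge1$: there is a path $\dot\theta=\A\theta+\sigma u$ with $\theta_0=y$ and $\theta_t=0$ for $t\ge\tau$, where $u$ is supported in $[\tau-1,\tau]$ and $|u|\le Ce^{-\lambda\tau}|y|$.

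Suppose that two laws $\Pm,\Qm$ of a system of particles have the same initial law, and that their forces differ by $e$. With $\mathcal A=\int|e_t|^2dt$, the density $\rho=d\Pm/d\Qm$ satisfies
\begin{equation}\label{eq:Girs}
\E_\Qm[\rho^p]\le e^{\frac12p(p-1)\|\mathcal A\|_\infty}\quad(p\ge1),\qquad\E_\Qm[\rho^3]\le\E_\Pm[e^{10\mathcal A}]^{\frac12}.
\end{equation}
For the second bound, write $\rho^2=e^{2\mathcal M-4\mathcal A}e^{5\mathcal A}$, where $\mathcal M$ is a $\Pm$-martingale with bracket $\mathcal A$, and use the Cauchy--Schwarz inequality.

A curve $h_t$ of signed measures on $\X^m$ is said to have \emph{flux} $(j^i)_{i\le m}$ if the $j^i_t$ are $\R^d$-valued measures, locally bounded in total variation, and
\[\langle h_t,\Phi\rangle=\langle h_0,P_t^{\otimes m}\Phi\rangle+\sum_i\int_0^t\langle j^i_s,D_iP^{\otimes m}_{t-s}\Phi\rangle\,ds\qquad\text{for all $\Phi$}.\]
Fluxes of tensor products obey the Leibniz rule. The mean-field equation says that $\mu_t$ has flux $b_t\mu_t$, where $b_t:=K*\mu_t$. By~\eqref{eq:grad} and Picard iteration it defines a flow $\mu_t=\Theta_t\mu_\circ$, and
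\begin{equation}\label{eq:stab0}
\|\Theta_t\nu-\Theta_t\nu'\|_{\TV}\le\|P_t^*(\nu-\nu')\|_{\TV}+2\|K\|_\infty\int_0^tq(t-s)\|\Theta_s\nu-\Theta_s\nu'\|_{\TV}\,ds.
\end{equation}
The first right-hand side term is at most $\min\{2,C(1+t^{-3/2})\dBL(\nu,\nu')\}$. Gr\"onwall's inequality thus gives
\begin{equation}\label{eq:stab}
\|\Theta_t\nu-\Theta_t\nu'\|_{\TV}\le C_\tau t^{-\frac12}\dBL(\nu,\nu')^{\frac13},\qquad0<t\le\tau.
\end{equation}
The family $(\mu_t)_t$ is tight by~\eqref{eq:OU}. Hence~(C) is equivalent to the same bound for $|\langle\mu^N_t-\mu_t,\phi\rangle|$, for each fixed bounded Lipschitz $\phi$.

We also use backward equations $\phi_s=P_{t-s}\phi+\int_s^tP_{r-s}g_r\,dr$. The choice $g_r=b_r\cdot D\phi_r$ defines the Markov propagator $\phi_s=P_{s,t}\phi$ of the force $b$. The linearized propagator $\phi_s=U_{s,t}\phi$ is defined by
\[g_r=b_r\cdot D\phi_r+\Kc_rD\phi_r,\qquad\Kc_r\xi:=\int K(z',\cdot)\cdot\xi(z')\,\mu_r(dz').\]
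Note that $\|\Kc_r\xi\|_\infty\le\|K\|_\infty\|\xi\|_{L^2(\mu_r)}$. In both cases, Picard iteration gives a unique solution, with $\|D\phi_s\|_\infty\le C_\tau(t-s)^{-1/2}[\phi]$ for $t-s\le\tau$. Duhamel's formula reads
\begin{equation}\label{eq:Duh}
U_{s,t}-P_{s,t}=\int_s^tP_{s,r}\Kc_rDU_{r,t}\,dr=\int_s^tU_{s,r}\Kc_rDP_{r,t}\,dr.
\end{equation}
For a process with force $f$, and for a curve $h$ with flux $j$, we have
\begin{align}
d\phi_s(Z_s)&=(f_s\cdot D\phi_s-g_s)(Z_s)\,ds+D\phi_s(Z_s)\cdot dB_s,\label{eq:Ito}\\
\tfrac d{ds}\langle h_s,\phi_s\rangle&=\langle j_s,D\phi_s\rangle-\langle h_s,g_s\rangle.\label{eq:dual}
\end{align}
These follow by Fubini's theorem from the case $g=0$, where $\phi_s$ is smooth. The second identity extends to tensor products of backward solutions. If $\bar Z$ is the mean-field particle and $\xi_s=DU_{s,t}\phi$, then~\eqref{eq:Ito} becomes
\begin{equation}\label{eq:Ito2}
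\phi(\bar Z_t)=U_{0,t}\phi(\bar Z_0)-\int_0^t\Kc_s\xi_s(\bar Z_s)\,ds+\int_0^t\xi_s(\bar Z_s)\cdot dB_s.
\end{equation}

\subsection{Ergodic estimates for a single particle}

\begin{lem}\label{lem:mix}
Let $\psi$ be the density of $P_{s,t}(z,\cdot)$ with respect to $P_{s,t}(z',\cdot)$. For each $\eta>0$ there are $\tau_\eta,C_\eta$ such that
\begin{gather}
\|P_{s,t}(z,\cdot)-P_{s,t}(z',\cdot)\|_{\TV}\le Ce^{-\lambda(t-s)}(1+|z-z'|),\label{eq:mixTV}\\
\|\psi-1\|_{L^4(P_{s,t}(z',\cdot))}\le C_\eta e^{-\lambda(t-s)+\eta|z-z'|^2}\qquad\text{if $t-s\ge\tau_\eta$}.\label{eq:mix4}
\end{gather}
These two bounds hold for any bounded Borel force, in any dimension. Moreover,
\begin{equation}\label{eq:mixD}
\|DP_{s,t}\phi\|_\infty\le\frac{Ce^{-\lambda(t-s)}}{(t-s)^{1/2}}\|\phi\|_\infty,\qquad\int_0^te^{2\lambda(t-s)}\|DP_{s,t}\phi\|^2_{L^2(\mu_s)}ds\le C\|\phi\|^2_{L^2(\mu_t)}.
\end{equation}
\end{lem}

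\begin{proof}
\step1 Proof of~\eqref{eq:mixTV} and~\eqref{eq:mix4}.\\
Let $Z$ start from $z$ at time $s$, and let $\theta$ steer $z-z'$ to $0$ in time $\tau$. Then $Z-\theta$ starts from $z'$ and equals $Z$ at time $s+\tau$. By~\eqref{eq:Girs} and Jensen's inequality,
\begin{equation}\label{eq:L8}
\|\psi\|_{L^8}\le\exp\big(C\tau+Ce^{-2\lambda\tau}|z-z'|^2\big)\qquad\text{for $t-s\ge\tau$}.
\end{equation}
We now follow~\cite{HM}. Fix $\tau\ge1$ with $|e^{\tau\A}|\le\frac12$. By~\eqref{eq:OU}, any coupling $(Z,Z')$ of the two laws at time $s+\tau$ satisfies $\E|Z-Z'|\le\frac12|z-z'|+C_1$. Since $1=\int\psi\le(\int\psi\wedge1)^{1/2}\|\psi\vee1\|_{L^2}$, the bound~\eqref{eq:L8} shows that the maximal coupling has $\Pm[Z=Z']\ge c_1>0$ when $|z-z'|\le4C_1$. It therefore contracts the metric $\mathbf1_{z\ne z'}+\frac{c_1}{2C_1}|z-z'|$ by a fixed factor less than $1$. Iteration gives~\eqref{eq:mixTV}. Interpolation with~\eqref{eq:L8}, for $\tau$ large, gives~\eqref{eq:mix4}.

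\step2 Proof of~\eqref{eq:mixD}.\\
For $t-s\le1$ the first bound is known. Otherwise, write $P_{s,t}=P_{s,s+1}P_{s+1,t}$ and estimate $[P_{s+1,t}\phi]$ by~\eqref{eq:mixTV}. For the second bound, \eqref{eq:Ito} gives
\[\int_0^s\|DP_{r,t}\phi\|^2_{L^2(\mu_r)}dr=\E\big[\Var(P_{s,t}\phi(\bar Z_s)\,|\,\bar Z_0)\big]\le\|\phi\|^2_{L^2(\mu_t)}.\]
Let $\nu_r$ be the conditional law of $\bar Z_r$ given $\bar Z_0$. By the Cauchy--Schwarz inequality and the convexity of the $\chi^2$ divergence, the conditional variance is at most
\[\langle\nu_t,\phi^2\rangle\iint\chi^2\big(P_{s,t}(z,\cdot)\,|\,P_{s,t}(z',\cdot)\big)\,\nu_s(dz)\nu_s(dz').\]
By~\eqref{eq:OU}, $\iint e^{2\eta|z-z'|^2}d\nu_sd\nu_s\le C$ for small $\eta$. Hence~\eqref{eq:mix4} improves the previous bound to $Ce^{-2\lambda(t-s)}\|\phi\|^2_{L^2(\mu_t)}$. The claim follows after decreasing $\lambda$.
\end{proof}

\subsection{Comparison with independent particles}
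The next lemma belongs to the circle of ideas of~\cite{JW,Lacker}.

\begin{lem}\label{lem:Lp}
Let the particles start independently with arbitrary laws $\nu^1,\ldots,\nu^N$, and set $\nu=\frac1N\sum_i\nu^i$. Let $\Pm$ be the law of the system on $[0,\tau]$. Let $\Qm$ be the law of independent particles with the same initial laws and with force $K*\Theta_t\nu$. Then $\|d\Pm/d\Qm\|_{L^p(\Qm)}\le2$ for some $p>1$ depending only on $\tau,d,\|K\|_\infty$.

Moreover, set $e^i_t=\frac1N\sum_{j\ne i}K(Z^i_t,Z^j_t)-K*\Theta_t\nu(Z^i_t)$. For $\delta>0$, $t\le\tau$ and $|\phi|\le1$, uniformly in the $\nu^i$,
\begin{equation}\label{eq:finite}
\Pm\big[|\langle\mu^N_t-\Theta_t\nu,\phi\rangle|>\delta\big]+\Pm\Big[\tfrac1N\sum_i\int_0^\tau|e^i_s|^2ds>\delta\Big]\le Ce^{-c_{\delta,\tau}N}.
\end{equation}
\end{lem}

\begin{proof}
Under $\Qm$, the average of the laws of the $Z^i_t$ is $\Theta_t\nu$. Given $Z^i_t$, the vector $Ne^i_t$ is thus a sum of independent, bounded, centered terms, plus $O(1)$. Hoeffding's inequality gives $\E_\Qm e^{cN|e^i_t|^2}\le2$. By Jensen's inequality, $A_t:=\sum_i|e^i_t|^2$ then satisfies $\E_\Qm e^{cA_t}\le2$.

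Let $\rho_t$ be the density on $[0,t]$, and let $p=p(t):=1+e^{-2t/c}$. It\^o's formula gives, with all expectations under $\Qm$,
\[\frac d{dt}\log\|\rho_t\|_{L^p}=\frac{p'}{p^2}\frac{\operatorname{Ent}(\rho_t^p)}{\E\rho_t^p}+\frac{p-1}2\frac{\E[\rho_t^pA_t]}{\E\rho_t^p}.\]
The entropy inequality yields $c\,\E[\rho_t^pA_t]\le\operatorname{Ent}(\rho_t^p)+\log2\cdot\E\rho_t^p$, and we have $p'/p^2\le-\frac{p-1}{2c}$. So the derivative is at most $\frac{p-1}{2c}\log2$, and $\|\rho_t\|_{L^{p(t)}}\le2$. Finally, \eqref{eq:finite} holds under $\Qm$ by the above bounds, and H\"older's inequality transfers it to $\Pm$.
\end{proof}

\subsection{Linear stability}
Condition~(S) improves itself, as in Datko's theorem~\cite{Datko}.

\begin{lem}\label{lem:S}
Condition \emph{(S)} is equivalent to each of the following, where $\xi_s=DU_{s,t}\phi$ and the constants $\alpha,C>0$ are independent of $t$ and $\phi$:
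\[\text{\emph{(S$'$)}}\quad\int_0^te^{2\alpha(t-s)}\|\xi_s\|^2_{L^2(\mu_s)}ds\le C\|\phi\|^2_{L^2(\mu_t)};\qquad\quad\text{\emph{(S$''$)}}\quad\int_0^t\|\xi_s\|_\infty\,ds\le C\|\phi\|_\infty.\]
\end{lem}

\begin{proof}
Unmarked norms are taken in $L^2$ of the mean-field law at the relevant time. Assume~(S) and set $\mathcal N_s(\psi)^2:=\int_0^s\|DU_{u,s}\psi\|^2du$. The second formula in~\eqref{eq:Duh}, Minkowski's inequality and~(S) give
\[\mathcal N_s(\psi)\le\Big(\int_0^s\|DP_{u,s}\psi\|^2du\Big)^{\frac12}+C\int_0^s\|DP_{u,s}\psi\|\,du\le C\Big(\int_0^se^{2\lambda(s-u)}\|DP_{u,s}\psi\|^2du\Big)^{\frac12}.\]
By~\eqref{eq:mixD}, it follows that $\mathcal N_s(P_{s,r}\chi)\le Ce^{-\lambda(r-s)}\|\chi\|$ for $r\ge s$. Expanding $U_{s,t}\phi$ by the first formula in~\eqref{eq:Duh}, we deduce
\[\int_0^s\|\xi_u\|^2du=\mathcal N_s(U_{s,t}\phi)^2\le Ce^{-2\lambda(t-s)}\|\phi\|^2+C\int_s^te^{-\lambda(r-s)}\|\xi_r\|^2dr.\]
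In particular $\int_0^t\|\xi_u\|^2du\le C\|\phi\|^2$. Now multiply by $2\alpha e^{2\alpha(t-s)}$, with $\alpha\le\lambda/4$, and integrate over $s\in[0,t]$:
\[\int_0^t(e^{2\alpha(t-u)}-1)\|\xi_u\|^2du\le C\alpha\|\phi\|^2+C\alpha\int_0^te^{2\alpha(t-r)}\|\xi_r\|^2dr.\]
For small $\alpha$ the last term is absorbed, which gives~(S$'$).

Next, (S$'$) implies~(S$''$) by the first formula in~\eqref{eq:Duh} and the first bound in~\eqref{eq:mixD}. Finally, under~(S$''$), the stochastic integral in~\eqref{eq:Ito2} is bounded by $C\|\phi\|_\infty$, and It\^o's isometry gives~(S).
\end{proof}

\section{A linear estimate uniform in the number of variables}\label{sec:lin}
We assume~(S) throughout this section. With $\alpha$ as in~(S$'$), define
\[J^0_t\phi:=U_{0,t}\phi\in L^2(\mu_\circ),\qquad J^1_t\phi:=\big(e^{\alpha(t-s)}DU_{s,t}\phi\big)_{0\le s\le t}\in L^2\big([0,t]\times\X,ds\,\mu_s(dz)\big)^d.\]
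By~\eqref{eq:Ito2}, the norms $\|\phi\|_{L^2(\mu_t)}$ and $\|J^0_t\phi\|$ differ by at most $C\|J^1_t\phi\|$. Together with~(S$'$), this gives
\begin{equation}\label{eq:J}
C^{-1}\|\phi\|^2_{L^2(\mu_t)}\le\|J^0_t\phi\|^2+\|J^1_t\phi\|^2\le C\|\phi\|^2_{L^2(\mu_t)},
\end{equation}
so both maps extend to $L^2(\mu_t)$. For $A\subset\set m$, let $J^A_t$ act on $L^2(\mu_t^{\otimes m})$ as $J^1_t$ in the variables of $A$ and as $J^0_t$ in the others. We define
\[|\Phi|_t:=\sum_{A\subset\set m}\|J^A_t\Phi\|,\qquad\tn h_t:=\sup\big\{\langle h,\Phi\rangle:|\Phi|_t\le1\big\}.\]
The supremum runs over finite sums of tensor products of bounded functions. For vector-valued objects we sum over components. The flux of the linearized equation in the variable $z_i$ is
\[\ell^ih:=K_{i*}\big(h\,\mu_{(*)}+\mu_{(i)}\,h|_{z_i\to z_*}\big).\]

\begin{prop}\label{prop:lin}
The following hold with $C$ independent of $m$ and $t$.
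\begin{enumerate}[(i)]
\item $C^{-m}\|h\|_{2,t}\le\tn h_t\le C^m\|h\|_{2,t}$.
\item $\tn{h\otimes h'}_t\le\tn h_t\tn{h'}_t$ and $\tn{K_{ij}h}_t+\tn{K_{i*}h}_t\le C\tn h_t$.
\item If $h_t$ has flux $(\ell^ih_t+u^i_t)_{i\le m}$, then
\[\tn{h_t}_t\le\|h_0\|_{2,0}+C\max_i\sup_{s\le t}\tn{u^i_s}_s.\]
\end{enumerate}
\end{prop}

\begin{proof}
Inequalities between nonnegative quadratic forms tensorize, so~\eqref{eq:J} gives~(i). By the Hahn--Banach theorem, we can write $\langle h,\Phi\rangle=\sum_A(f_A,J^A_t\Phi)$ with $\max_A\|f_A\|=\tn h_t$. Taking tensor products of two such representations gives the first bound in~(ii). The adjoints of $K_{ij}$ and $K_{i*}$ are bounded on $L^2$ and involve only two variables. Applying~\eqref{eq:J} in those variables, and leaving the other factors of $J^A_t$ untouched, gives the second bound.

For~(iii), set $\Phi_s:=U_{s,t}^{\otimes m}\Phi$. By~\eqref{eq:dual},
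\[\langle h_t,\Phi\rangle=\langle h_0,\Phi_0\rangle+\sum_i\int_0^t\langle u^i_s,D_i\Phi_s\rangle\,ds.\]
Since $\Phi_0=J^\varnothing_t\Phi$, it suffices to show that $\sum_i\int_0^t|D_i\Phi_s|_s\,ds\le C|\Phi|_t$.

For $i\in A$, let $n_{A,i}(s)$ be the norm of the function obtained from $D_i\Phi_s$ by applying $J^1_s$ in the variables of $A\setminus\{i\}$ and $J^0_s$ in those outside $A$. The variable $z_i$ is measured in $L^2(\mu_s)$. Using~\eqref{eq:J} in this variable, we get
\[|D_i\Phi_s|_s\le C\sum_{A\ni i}n_{A,i}(s).\]
If $\sharp A=k\ge1$, then $J^A_t\Phi$ depends on $k$ times $(s_i)_{i\in A}\in[0,t]^k$. Split this cube according to which time is the largest, and use $U_{r,s}U_{s,t}=U_{r,t}$. This gives the identity
\[\|J^A_t\Phi\|^2=\sum_{i\in A}\int_0^te^{2k\alpha(t-s)}n_{A,i}(s)^2\,ds.\]
By the Cauchy--Schwarz inequality,
\[\sum_{i\in A}\int_0^tn_{A,i}(s)\,ds\le\Big(k\int_0^\infty e^{-2k\alpha s}ds\Big)^{\frac12}\|J^A_t\Phi\|=(2\alpha)^{-\frac12}\|J^A_t\Phi\|.\]
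It remains to sum over $A$.
\end{proof}

\section{Higher-order propagation of chaos}\label{sec:suff}
In this section we assume~(S) and~(C), and we prove~\eqref{eq:E}. We drop the superscript $N$ from marginals and correlation functions.

\subsection{A priori bounds}
Consider the linear correlations $H^k:=\sum_{A\subset\set k}(-1)^{k-\sharp A}F^A\mu^{\otimes(\set k\setminus A)}$. They satisfy $F^I=\sum_{B\subset I}H^B\mu^{\otimes(I\setminus B)}$.

\begin{lem}\label{lem:apriori}
We have $\|F^m_t\|_{2,t}\le C^m$ for all $m\le N$ and $t\ge0$. Moreover, for each $\delta>0$ there are $\e_\delta,C_\delta>0$ such that $\|H^k_t\|_{2,t}\le C_\delta\delta^k$ for all $k\le\e_\delta N$ and $t\ge0$.
\end{lem}

\begin{proof}
\step1 Reduction to the force defect.\\
Fix $\eta\in(0,1)$, let $\tau$ be large, and set $s=(t-\tau)_+$. Let $\Qm$ be the law obtained from $\Pm$ by replacing the forces on the first $m$ particles, during $[s,t]$, by the mean-field force $b$. By~\eqref{eq:Girs} and H\"older's inequality, for $\Phi\ge0$,
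\[\langle F^m_t,\Phi\rangle\le\E\big[e^{10(y_1+\ldots+y_m)}\big]^{\frac16}\big\langle F^m_s,P_{s,t}^{\otimes m}\Phi^{\frac32}\big\rangle^{\frac23},\qquad y_i:=\int_s^t\Big|\tfrac1N\sum_{j\ne i}K(Z^i_r,Z^j_r)-b_r(Z^i_r)\Big|^2dr.\]
If $s=0$, the last factor is at most $\|\Phi\|_{L^2(\mu_t^{\otimes m})}$.

Now let $s>0$. By~\eqref{eq:OU}, both $F^m_s$ and $\mu_s^{\otimes m}$ can be coupled with the law of $m$ free particles so that each particle moves by a bounded amount. Gluing these couplings, we couple $F^m_s$ with $\mu_s^{\otimes m}$ so that $\max_i|z_i-z_i'|\le C$. For such pairs, \eqref{eq:mix4} gives $\|\psi\|_{L^4}\le e^\eta$ once $\tau$ is large enough. By H\"older's inequality,
\[P^{\otimes m}_{s,t}\Phi^{\frac32}(z_1,\ldots,z_m)\le e^{\eta m}\big(P_{s,t}^{\otimes m}\Phi^2(z_1',\ldots,z_m')\big)^{\frac34}.\]
Integrating over the coupling and using duality, we get in both cases
\[\|F^m_t\|_{2,t}\le e^{\eta m}\,\E\big[e^{10(y_1+\ldots+y_m)}\big]^{\frac16}.\]
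Since $y_i\le C\tau$, this proves the first claim.

\step2 Use of concentration.\\
Set $\bar y=\frac1N\sum_{i\le N}y_i$. By exchangeability and Maclaurin's inequality,
\[\E\big[e^{10(y_1+\ldots+y_m)}\big]\le\E\Big[\Big(\tfrac1N\sum_{i\le N}e^{10y_i}\Big)^m\Big]\le\E\big[(1+C_\tau\bar y)^m\big].\]
Apply~\eqref{eq:finite} conditionally on the configuration at time $s$. Then compare $\Theta_{r-s}\mu^N_s$ with $\mu_r$ by means of~\eqref{eq:stab} and~(C). This gives $\Pm[C_\tau\bar y>\eta]\le C_\eta e^{-c_\eta N}$, uniformly in $t$. The last expectation is thus at most $e^{\eta m}+C_\eta e^{-c_\eta N}C_\eta^m$. Hence $\|F^m_t\|_{2,t}\le C_\eta e^{2\eta m}$ whenever $m/N$ is small enough, depending on $\eta$.

The terms $H^B\mu^{\otimes(\set m\setminus B)}$ have orthogonal densities in $L^2(\mu_t^{\otimes m})$. Therefore $\binom mk\|H^k_t\|^2_{2,t}\le\|F^m_t\|^2_{2,t}$. With $m=\lceil k/\eta\rceil$ we have $\binom mk\ge\eta^{-k}$, so $\|H^k_t\|_{2,t}\le C_\eta(e^2\sqrt\eta)^k$. It remains to choose $\eta$ small.
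\end{proof}

\subsection{The truncated hierarchy}
Sequences $h=(h^m)_{m\ge0}$ of symmetric measures form a commutative algebra for the product $(h\star h')^I=\sum_{A\subset I}h^Ah'^{\,I\setminus A}$. We denote by $\exp$ and $\log$ the corresponding power series, and we view $\mu$ as a sequence concentrated on $m=1$. For each $x>0$, the norm
\[\|h\|_{(x)}:=\sum_m\frac{x^m}{m!}\|h^m\|_{2,t}\]
is submultiplicative. Set
\[\tilde F^m:=\frac{N(N-1)\cdots(N-m+1)}{N^m}F^m,\]
which is $0$ for $m>N$. The components of $\log\tilde F$ are the rescaled factorial cumulants. By It\^o's formula, $\tilde F^I$ has flux
\begin{equation}\label{eq:BBGKY}
\tfrac1N\sum_{j\in I\setminus i}K_{ij}\tilde F^I+K_{i*}\tilde F^{I*},\qquad i\in I.
\end{equation}
This is the BBGKY hierarchy. Since $\sum_m\frac{x^m}{m!}\frac{N\cdots(N-m+1)}{N^m}=(1+\frac xN)^N$, the components of $\log\tilde F_0$ are $(-1)^{m-1}(m-1)!N^{1-m}\mu_\circ^{\otimes m}$.

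Given $\e>0$, let $n=\lfloor\e N\rfloor$, and assume that $n\ge2$. We look for a sequence $S$ with $S^0=0$ and $S^m=0$ for $m>n$. For $1\le\sharp I\le n$, we require that $S^I$ have the above initial value, and flux
\begin{equation}\label{eq:S}
\tfrac1N\sum_{j\in I\setminus i}K_{ij}\Big(S^I+\sum_{i\in A\subset I\setminus j}S^AS^{I\setminus A}\Big)+K_{i*}\Big(S^{I*}+\sum_{i\in A\subset I}S^AS^{I*\setminus A}\Big).
\end{equation}
Then $\exp S$ satisfies~\eqref{eq:BBGKY} for $\sharp I\le n$. Indeed, apply the Leibniz rule to $(\exp S)^I=\sum_{\pi\vdash I}\prod_{B\in\pi}S^B$. The two terms in each bracket of~\eqref{eq:S} produce the partitions in which $j$, or $*$, does or does not lie in the block of $i$.

\begin{lem}\label{lem:trunc}
There are $\e_0,C>0$ such that, for all $\e\le\e_0$, this system has a solution $S=\mu+T$ with
\[\|T^1_t\|_{2,t}\le CN^{-1},\qquad\|T^m_t\|_{2,t}\le C^m(m-1)!\,N^{1-m}\qquad\text{for all $m\ge2$ and $t\ge0$}.\]
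\end{lem}

\begin{proof}
In terms of $T$, the system says that $T^I$ has flux $\ell^iT^I+u^{I,i}$, where
\[u^{I,i}=\tfrac1N\sum_{j\in I\setminus i}K_{ij}\Big(T^I+\sum_{i\in A\subset I\setminus j}S^AS^{I\setminus A}\Big)+K_{i*}\Big(T^{I*}+\sum_{i\in A\subset I}T^AT^{I*\setminus A}\Big).\]
Given $T$, let $\hat T$ solve the linear equations with these sources and with the prescribed initial values. Set
\[a_m:=\frac{N^{m-1}}{(m-1)!}\sup_t\tn{T^m_t}_t,\]
and define $\hat a_m$ and $\tilde a_m$ in the same way from $\hat T$ and $S$. Note that $\tilde a_m\le a_m+C\mathbf1_{m=1}$.

The two sums over $A$ contain respectively $\binom{m-2}{k-1}$ and $\binom{m-1}{k-1}$ sets of size $k$. Moreover,
\[\tbinom{m-2}{k-1}(k-1)!(m-k-1)!=(m-2)!,\qquad\tbinom{m-1}{k-1}(k-1)!(m-k)!=(m-1)!.\]
Proposition~\ref{prop:lin} therefore gives, for $m\le n$,
\begin{equation}\label{eq:rec}
\hat a_m\le\mathbf1_{m\ge2}+C\Big(\frac mN(a_m+a_{m+1})+\sum_{k+l=m}\tilde a_k\tilde a_l+\sum_{k+l=m+1}a_ka_l\Big).
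\end{equation}
Consider the norm $\mathsf a:=\sum_{m\le n}r^{m-1}a_m$, with $r\le\frac12$, and let $\e\le r^2$. Summing~\eqref{eq:rec}, we find
\[\hat{\mathsf a}\le2r+C\big(r\mathsf a+r(1+\mathsf a)^2+\mathsf a^2\big)\le C_1(r+\mathsf a^2)\qquad\text{if $\mathsf a\le1$}.\]
For small $r$, the ball $\mathsf a\le2C_1r$ is thus preserved. The same estimates applied to differences show that $T\mapsto\hat T$ has Lipschitz constant $O(r)$ on this ball. We fix $r$ small and obtain a fixed point, with $a_m\le2C_1r^{2-m}$. For $m=1$, the inequality~\eqref{eq:rec} reads $a_1\le C(N^{-1}+a_1^2)$, so $a_1\le CN^{-1}$. We conclude by Proposition~\ref{prop:lin}(i).
\end{proof}

In particular, there is $\rho_0>0$, independent of $\e$, such that
\begin{equation}\label{eq:Tx}
\|T\|_{(x)}\le C(x+x^2)/N\qquad\text{for $x\le\rho_0N$}.
\end{equation}

\subsection{The truncation error}

\begin{lem}\label{lem:log}
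For $N$ large, the sequence $\hat S:=\log\tilde F$ satisfies $\|\hat S^m_t\|_{2,t}\le C^mm!\,N^{1-m}$ for all $m\ge1$ and $t\ge0$. Moreover, $\|F^1_t-\mu_t\|_{2,t}\le CN^{-1}$.
\end{lem}

\begin{proof}
Set $Y:=\tilde F\star\exp(-\mu)$, $\bar Y:=\exp T$, and $\Delta:=Y-\bar Y$.

\step1 Reduction to the order $n+1$.\\
By~\eqref{eq:BBGKY} and the Leibniz rule, $Y^I$ has flux
\[\ell^iY^I+K_{i*}Y^{I*}+\tfrac1N\sum_{j\in I\setminus i}K_{ij}\big(Y^I+\mu_{(i)}Y^{I\setminus i}+\mu_{(j)}Y^{I\setminus j}+\mu_{(i)}\mu_{(j)}Y^{I\setminus\{i,j\}}\big).\]
Here we used that the last bracket equals $\sum_{\{i,j\}\subset A\subset I}(-1)^{\sharp(I\setminus A)}\tilde F^A\mu^{\otimes(I\setminus A)}$, and the same identity with $*$ in place of $j$. For $\sharp I\le n$, these linear equations are also satisfied by $\bar Y=\exp S\star\exp(-\mu)$, with the same initial values.

The quantities $d_m:=\sup_t\tn{\Delta^m_t}_t$ are finite by Lemmas~\ref{lem:apriori} and~\ref{lem:trunc}. With $d_0=d_{-1}=0$, Proposition~\ref{prop:lin} gives
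\[d_m\le C_2d_{m+1}+C_2\e(d_m+d_{m-1}+d_{m-2}),\qquad1\le m\le n,\]
where $C_2\ge1$. Take $R=4C_2$ and $\e\le(12C_2R^2)^{-1}$. Then $\max_{m\le n}R^md_m\le\frac12\max_{m\le n+1}R^md_m$, and so
\begin{equation}\label{eq:top}
\max_{m\le n}R^md_m\le R^{n+1}d_{n+1}.
\end{equation}

\step2 Estimate at the order $k=n+1$.\\
Fix $\delta\in(0,1)$ and set $x=k/\delta$. We take $\e$ small depending on $\delta$. By~\eqref{eq:Tx},
\[\|\bar Y^k\|_{2,t}\le k!\,x^{-k}e^{C+Cx^2/N}\le C(3\delta)^k.\]
Next, expand the marginals in linear correlations. This gives $Y^k=\sum_{B\subset\set k}w_{\sharp B,k-\sharp B}H^B\mu^{\otimes(\set k\setminus B)}$, where
\[\sum_{l\ge0}w_{j,l}\frac{x^l}{l!}=\frac{N(N-1)\cdots(N-j+1)}{N^j}\,e^{-x}\Big(1+\frac xN\Big)^{N-j}.\]
Expanding the logarithm of $e^{-x}(1+\frac xN)^{N-j}$ shows that $\sum_l|w_{j,l}|\frac{x^l}{l!}\le e^{(jx+x^2)/N}$ for $x\le N/2$. Lemma~\ref{lem:apriori} then yields
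\[\|Y^k\|_{2,t}\le k!\,x^{-k}\,C_\delta e^{\delta x}e^{(kx+x^2)/N}\le C_\delta(3\delta)^k.\]
The right-hand side of~\eqref{eq:top} is thus at most $C_\delta(C_3\delta)^{n+1}$, with $C_3$ independent of $\delta$ and $\e$. We now fix $\delta=(eC_3)^{-1}$, and then $\e$. We obtain
\begin{equation}\label{eq:Delta}
\|\Delta^m_t\|_{2,t}\le C^me^{-n},\qquad1\le m\le n.
\end{equation}
Since $F^1-\mu=T^1+\Delta^1$, the second claim follows.

\step3 Conclusion.\\
By Lemma~\ref{lem:apriori} and~\eqref{eq:Tx}, we have $\|\Delta\|_{(\rho_0N)}\le e^{CN}$. For $\rho\le\rho_0$, use this for the orders $m>n$, and~\eqref{eq:Delta} for the others:
\[\|\Delta\star\exp(-T)\|_{(\rho N)}\le e^{C\rho N}\big(e^{-n+C\rho N}+(\rho/\rho_0)^ne^{CN}\big).\]
Since $n=\lfloor\e N\rfloor$, we can fix $\rho>0$ such that this is at most $\frac12$ for all large $N$. Now
\[\tilde F=\exp S\star\big(1+\Delta\star\exp(-T)\big),\]
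so $\|\hat S\|_{(\rho N)}\le\|S\|_{(\rho N)}+\log2\le CN$. This is the first claim.
\end{proof}

\subsection{From factorial cumulants to correlations}
We use Szeg\H o's composition theorem~\cite[\S16]{Marden}, applied to reversed polynomials, in the following form. Let $a_0=b_0=1$. Suppose that $\sum_{m\le N}\binom Nma_mu^m$ has no zero in $|u|\le r_1$, and that $\sum_{m\le N}\binom Nmb_mu^m$ has no zero in $|u|\le r_2$. Then $\sum_{m\le N}\binom Nma_mb_mu^m$ has no zero in $|u|\le r_1r_2$.

The transformation in the next lemma is, up to normalization, the one that defines finite free cumulants~\cite{AP}.

\begin{lem}\label{lem:Szego}
Given indeterminates $s_1,\ldots,s_N$, define $a_m$ and $g_m$, modulo $u^{N+1}$, by
\[\sum_m\binom Nma_mu^m=\exp\Big(N\sum_{k\ge1}s_ku^k\Big),\qquad\sum_ma_m\frac{(Nu)^m}{m!}=\exp\Big(N\sum_{m\ge1}g_mu^m\Big).\]
Then $g_m$ is a polynomial in $s$, homogeneous of degree $m$ when $s_k$ is given degree $k$. The absolute values of its coefficients sum to at most $800^m$.
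\end{lem}

\begin{proof}
Homogeneity follows by rescaling $u$. Take complex values with $|s_k|\le1$, and set $f(u)=\exp(N\sum_ks_ku^k)$. For $|u|\le\frac12$ we have $|\sum_ks_ku^k|\le2|u|$, so the $m$th Taylor coefficient of $f$ is at most $e^N2^m$. On the disc $|u|\le\frac1{20}$, the Taylor remainder beyond degree $N$ is therefore smaller than
\[(e/10)^N<e^{-N/10}\le|f(u)|.\]
Hence $\sum_m\binom Nma_mu^m$ has no zero in this disc. The case $s=(1,0,\ldots,0)$ shows the same for $\sum_{m\le N}(Nu)^m/m!$. By the composition theorem,
\[\sum_{m\le N}a_m\frac{(Nu)^m}{m!}=\prod_{j=1}^N(1-x_ju),\qquad|x_j|\le400.\]
It follows that $|g_m|=\frac1{mN}|\sum_jx_j^m|\le400^m$ on the unit polydisc. By Cauchy's estimate, each coefficient of $g_m$ obeys the same bound. The monomials correspond to partitions of the integer $m$, so there are at most $2^m$ of them.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{th:gen}]
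Consider the commutative algebra of symmetric measures with the symmetrized tensor product, for which $\|\cdot\|_{2,t}$ is submultiplicative. The map $h\mapsto\sum_m\frac{(Nu)^m}{m!}h^m$ turns $\star$ into this product. The identities of Lemma~\ref{lem:Szego} thus hold in this algebra with
\[a_m=F^m,\qquad s_k=\frac{N^{k-1}}{k!}\hat S^k,\qquad g_m=\frac{N^{m-1}}{m!}G^m.\]
By Lemma~\ref{lem:log} we have $\|s_k\|_{2,t}\le C^k$. Hence $\|g_m\|_{2,t}\le(800C)^m$ for all $m\le N$. As $m!\le2^m(m-1)!$, this proves~\eqref{eq:E} for large $N$. The finitely many remaining values of $N$ are covered by the first bound in Lemma~\ref{lem:apriori}.
\end{proof}

\section{Necessity of stability and concentration}\label{sec:nec}
The two lemmas of this section complete the proof of Theorem~\ref{th:gen}.

\begin{lem}
If~\eqref{eq:E} holds, then $\Pm[|\langle\mu^N_t-\mu_t,\phi\rangle|\ge r]\le Ce^{-cNr^2}$ for all Borel $|\phi|\le1$ and all $r,t\ge0$. In particular, \emph{(C)} holds.
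\end{lem}

\begin{proof}
We may assume that $\langle\mu_t,\phi\rangle=0$ and $r\le1$. Let $|u|\le c$. We use $e^{y-y^2}\le1+y$ for small $y$, the bound $\binom Nm\le N^m/m!$, and the cluster expansion $F^I=\sum_{\pi\vdash I}\prod_{B\in\pi}G^B$. This gives
\[e^{-Nu^2}\E\big[e^{uN\langle\mu^N_t,\phi\rangle}\big]\le\sum_m\binom Nmu^m\langle F^m_t,\phi^{\otimes m}\rangle\le\exp\Big(\sum_{m=1}^N\frac{|Nu|^m}{m!}|\langle G^m_t,\phi^{\otimes m}\rangle|\Big)\le e^{C+CNu^2}.\]
Markov's inequality concludes the proof.
\end{proof}

\begin{lem}\label{lem:nec}
If $\|G^{2,N}_t\|_{\TV}\le CN^{-1}$ for all $N$ and $t$, then \emph{(S)} holds and $\|F^{1,N}_t-\mu_t\|_{\TV}\le CN^{-1}$.
\end{lem}

\begin{proof}
\step1 Proof of~(S).\\
Fix $t$ and $|\phi|\le1$, and set $\phi_s=U_{s,t}\phi$ and $\xi_s=D\phi_s$. The assumption gives $N\Var\langle\mu^N_t,\phi\rangle\le C$. By~\eqref{eq:Ito}, up to an additive deterministic constant,
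\[\langle\mu^N_t,\phi\rangle=\langle\mu^N_0,\phi_0\rangle+\frac1N\sum_i\int_0^t\xi_s(Z^i_s)\cdot dB^i_s+\int_0^t\mathcal R_s\,ds,\]
where
\[\mathcal R_s=\iint\xi_s(z)\cdot K(z,z')\,(\mu^N_s-\mu_s)^{\otimes2}(dz,dz')+O(N^{-1}\|\xi_s\|_\infty).\]
Under $\mu_s^{\otimes N}$, the double integral is a degenerate quadratic statistic with bounded kernel. Its $L^p$ norm is thus at most $C_pN^{-1}\|\xi_s\|_\infty$ for each $p<\infty$. By Lemma~\ref{lem:Lp}, the term $\int_0^t\mathcal R_s\,ds$ is then $O(N^{-1})$ in $L^2(\Pm)$, for fixed $t$.

The stochastic integral is orthogonal to functions of the initial data. Hence $\int_0^t\langle F^{1,N}_s,|\xi_s|^2\rangle\,ds\le C+o(1)$ as $N\uparrow\infty$, with $C$ independent of $t$. By~\eqref{eq:finite}, $F^{1,N}_s\to\mu_s$ against bounded functions. Fatou's lemma gives~(S).

\step2 Mean-field approximation.\\
The difference $h=F^{1,N}-\mu$ has flux $\ell^1h+K_{1*}(h\otimes h+G^{2,N}-\frac1NF^{2,N})$. By~\eqref{eq:dual} and~(S$''$), the quantity $y(t):=\sup_{s\le t}\|h_s\|_{\TV}$ satisfies $y\le C(N^{-1}+y^2)$. Also $y(0)=0$. Moreover $y$ is continuous, since the flux is bounded and so $\|h_{t'}\|_{\TV}\le\|h_t\|_{\TV}+C(t'-t)^{1/2}$ for $t'\ge t$. Thus $y\le2CN^{-1}$ for large $N$.
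\end{proof}

\section{The free energy criterion}\label{sec:Gibbs}
Except in Corollary~\ref{cor:all}(a), we are now in the gradient case. If $V$ is a bounded Lipschitz function of the position, then $e^{-V}\gamma$ is invariant for the force $-\beta^{-1}\nabla V$. This is immediate for smooth $V$, and it passes to the limit in the mild formulation. In particular, solutions of the Gibbs equation are steady states. By the same argument on $\X^N$, the measure
\[M^N\propto e^{-N\Wc(\mu^N)}\gamma^{\otimes N}\]
is invariant for the particle system. By~\eqref{eq:mixTV} on $\X^N$, we have $F^{N,N}_t\to M^N$ in total variation as $t\uparrow\infty$.

By the theorems of Sanov and Varadhan~\cite{DZ}, the empirical measure satisfies a large deviation principle under $M^N$, with good rate function $\Fc-\min\Fc$. If $M$ solves the Gibbs equation, a direct computation gives
\begin{equation}\label{eq:MN}
M^N=\mathcal Z_N^{-1}e^{-N\Wc(\mu^N-M)}M^{\otimes N},\qquad\Fc(\nu)-\Fc(M)=\Hc(\nu|M)+\Wc(\nu-M).
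\end{equation}
If $M$ is a minimizer, Varadhan's lemma gives $\mathcal Z_N=e^{o(N)}$.

Let $(h_k)_k$ be an orthonormal basis of the mean-zero subspace of $L^2(M)$ that diagonalizes the compact quadratic form $2\Wc(hM)$, with eigenvalues $w_k$. Then $w_kh_k=\beta\kappa W*(h_kM)$ up to an additive constant. Nondegeneracy means that $\inf_k(1+w_k)>0$.

\subsection{Linear stability}

\begin{lem}\label{lem:SM}
If $\mu_t$ converges weakly to a nondegenerate solution $M$ of the Gibbs equation, then \emph{(S)} holds.
\end{lem}

\begin{proof}
\step1 The case $\mu_\circ=M$.\\
Set $b=K*M$ and $\chi=w_kh_k$. The measure $e^{-\e\chi}M$ is invariant for the force $b+\e K*(h_kM)$. Differentiating at $\e=0$, we find that the constant curve $\chi M$ has flux $(\chi b-K*(h_kM))M$. Let $\phi_s=U_{s,t}\phi$, $\xi_s=D\phi_s$, and $y_k(s)=\langle h_kM,\phi_s\rangle$. Then~\eqref{eq:dual} gives
\[\tfrac d{ds}(w_ky_k)=-(1+w_k)\langle h_kM,\Kc\xi_s\rangle.\]
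Multiplying by $2y_k/(1+w_k)$ and summing over $k$, we get
\[\frac d{ds}\sum_k\frac{w_k}{1+w_k}y_k^2=-2\Cov_M(\phi_s,\Kc\xi_s).\]
On the other hand, \eqref{eq:Ito} gives
\[\frac d{ds}\sum_ky_k^2=\frac d{ds}\Var_M(\phi_s)=\|\xi_s\|^2_{L^2(M)}-2\Cov_M(\phi_s,\Kc\xi_s).\]
Subtracting and integrating in time, we obtain
\[\int_0^t\|\xi_s\|^2_{L^2(M)}ds\le\sum_k\frac{y_k(t)^2}{1+w_k}\le C\Var_M(\phi).\]
By Lemma~\ref{lem:S}, the propagator $U^M$ linearized at $M$ satisfies~(S$''$).

\step2 The general case.\\
By~\eqref{eq:stab}, $\mu_t\to M$ in total variation. The backward equation along $(\mu_s)_s$ is the one at $M$, with an additional source bounded by $C\|\mu_s-M\|_{\TV}\|\xi_s\|_\infty$. Duhamel's formula and~(S$''$) for $U^M$ give, for $t\ge t_0$,
\[\int_{t_0}^t\|\xi_s\|_\infty ds\le C\|\phi\|_\infty+C\sup_{s\ge t_0}\|\mu_s-M\|_{\TV}\int_{t_0}^t\|\xi_s\|_\infty ds.\]
We fix $t_0$ so large that the last term can be absorbed. Then also $\|U_{t_0,t}\phi\|_\infty\le C\|\phi\|_\infty$. The local estimate of Section~\ref{sec:mild} covers the interval $[0,t_0]$, and~(S$''$) follows.
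\end{proof}

\subsection{Concentration}

\begin{lem}\label{lem:CM}
Assume that $M$ is the unique minimizer of $\Fc$, that $\mu_t\to M$ weakly, and that $\mu_\circ$ has a moment of order $p>0$. Then \emph{(C)} holds.
\end{lem}

\begin{proof}
Fix $\delta>0$. For $\mathbf z\in\X^N$, let $g^\delta_t(\mathbf z)$ be the probability that $\dBL(\mu^N_t,M)>\delta$ when the system starts from $\mathbf z$.

\step1 Starting from $M^{\otimes N}$.\\
By invariance and large deviations, $\langle M^N,g^\delta_t\rangle\le Ce^{-cN}$ for all $t$. Let $\eta>0$. Under $M^{\otimes N}$, the event $\Wc(\mu^N-M)>\eta$ has exponentially small probability. On its complement, \eqref{eq:MN} gives $dM^{\otimes N}/dM^N\le\mathcal Z_Ne^{\eta N}$. Taking $\eta$ small, we find $c_1>0$ such that
\[\langle M^{\otimes N},g_t^\delta\rangle\le Ce^{-c_1N}\qquad\text{for all $t\ge0$}.\]

\step2 Starting from $\mu_{t_0}^{\otimes N}$, with $t_0$ large.\\
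Let $(z_i,z_i')$ be i.i.d.\ maximal couplings of $\mu_{t_0}$ and $M$, and set
\[\tau_i:=\mathbf1_{z_i\ne z_i'}\big(1+\lambda^{-1}\log(1+|z_i-z_i'|)\big).\]
The moments of order $p$ of $\mu_t$ are bounded by~\eqref{eq:OU}. So $\tau_1$ has an exponential moment, uniformly in $t_0$. By~\eqref{eq:stab}, we also have $\Pm[\tau_1\ne0]\to0$ as $t_0\uparrow\infty$. Given $\eta>0$, we can therefore choose $t_0$ such that $\Pm[\sum_i\tau_i>\eta N]\le e^{-cN}$.

Let $\theta^i$ steer $z_i-z_i'$ to $0$ in time $\tau_i$, with $\theta^i=0$ if $\tau_i=0$. The controls are bounded by $C$. If $\mathbf Z$ is the system started from $\mathbf z$, then $\mathbf Z-\boldsymbol\theta$ starts from $\mathbf z'$. It solves the particle system with additional forces
\[|e^i_t|\le C\mathbf1_{t<\tau_i}+CN^{-1}\sharp\{j:t<\tau_j\}.\]
Hence $\sum_i\int_0^\infty|e^i_t|^2dt\le C\sum_i\tau_i$. Moreover, the empirical measures of $\mathbf Z_t$ and $\mathbf Z_t-\boldsymbol\theta_t$ are at distance at most $\frac2N\sum_i\tau_i$. If $\sum_i\tau_i\le\eta N$ and $2\eta\le\delta$, then~\eqref{eq:Girs} and the Cauchy--Schwarz inequality give
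\[g^{2\delta}_t(\mathbf z)\le e^{C\eta N}g^\delta_t(\mathbf z')^{\frac12}.\]
We average over the coupling and choose $\eta$ small with respect to $c_1$. This yields $\langle\mu_{t_0}^{\otimes N},g_t^{2\delta}\rangle\le Ce^{-cN}$ for all $t$.

\step3 Conclusion.\\
By Lemma~\ref{lem:Lp} and H\"older's inequality, the same bound holds, with a smaller $c$, for $F^{N,N}_{t_0}$ in place of $\mu_{t_0}^{\otimes N}$. We may assume that $\dBL(\mu_t,M)\le\delta$ for $t\ge t_0$. This proves the bound in~(C), with $3\delta$ in place of $\delta$, for $t\ge t_0$. Earlier times are covered by~\eqref{eq:finite}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Lemmas~\ref{lem:SM} and~\ref{lem:CM} and Theorem~\ref{th:gen} show that~(iii) implies~(i). Clearly (i) implies~(ii).

Assume~(ii), and denote by $M^{m,N}$ the marginals of $M^N$. By Lemma~\ref{lem:nec} and the ergodicity of the particle system, $\limsup_t\|\mu_t-M^{1,N}\|_{\TV}\le CN^{-1}$ for every $N$. So $\mu_t$ converges in total variation to some $M$, and $\|M^{2,N}-M^{\otimes2}\|_{\TV}\le CN^{-1}$. It follows that
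\begin{equation}\label{eq:eqvar}
\big\|\E_{M^N}[(\mu^N-M)^{\otimes2}]\big\|_{\TV}\le CN^{-1}.
\end{equation}
Thus $\mu^N\to M$ in probability under $M^N$, and $M$ is a minimizer by the large deviation principle. By~\eqref{eq:MN} and~\eqref{eq:eqvar},
\[\log\mathcal Z_N=-\Hc(M^N|M^{\otimes N})-N\E_{M^N}[\Wc(\mu^N-M)]\le C.\]
Using~\eqref{eq:MN} again, we obtain for every probability measure $\nu$,
\begin{equation}\label{eq:ent}
\Hc(\nu^{\otimes N}|M^N)\le N(\Fc(\nu)-\Fc(M))+C.
\end{equation}
We combine this with the entropy inequality $\Pm[E]\log\frac1{\Qm[E]}\le\Hc(\Pm|\Qm)+\log2$.

Suppose that $\nu\ne M$ is another minimizer. The event that $\mu^N$ is close to $\nu$ has probability tending to $1$ under $\nu^{\otimes N}$, and to $0$ under $M^N$. This contradicts~\eqref{eq:ent}.

Suppose that $M$ is degenerate. Then $w_k\le-1$ for some $k$, and $h_k$ is bounded. Given $r>0$, take $\nu=(1+rN^{-1/2}h_k)M$. As $N\uparrow\infty$, the right-hand side of~\eqref{eq:ent} tends to $\frac12r^2(1+w_k)+C\le C$. Now consider the event $N^{1/2}\langle\mu^N,h_k\rangle\ge r/2$. By Chebyshev's inequality and~\eqref{eq:eqvar}, its probability is at least $1-Cr^{-2}$ under $\nu^{\otimes N}$, and at most $Cr^{-2}$ under $M^N$. For large $r$ this is again a contradiction. Hence (iii) holds.\qed

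\subsection{Proof of Corollary~\ref{cor:all}}
Call \emph{eternal} a mean-field solution $(\nu_t)_{t\in\R}$ with tight range, and let $\mathcal S$ be the set of all values of eternal solutions. Letting the initial time tend to $-\infty$ in~\eqref{eq:OU}, we see that each $\nu\in\mathcal S$ can be coupled with $\gamma$ at a uniformly bounded distance. By~\eqref{eq:stab} and diagonal extraction, $\mathcal S$ is nonempty and weakly compact. Since $\Theta_1\mathcal S=\mathcal S$, it is also compact in total variation.

\step1 If $\mathcal S=\{M\}$, then $\mu_t\to M$ and~(C) holds, for every $\mu_\circ$.\\
Let $\mathcal T$ be a tight set. Then $\bigcup_t\Theta_t\mathcal T$ is tight. By diagonal extraction, all limit points of $\Theta_\tau\nu$, with $\tau\uparrow\infty$ and $\nu\in\mathcal T$, belong to $\mathcal S$. So $\Theta_\tau\nu\to M$ uniformly on $\mathcal T$, and in particular $\mu_t\to M$.

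Let $\nu^N_s$ be the empirical measure of the points $Z^i_s-e^{s\A}Z^i_0$. By~\eqref{eq:OU}, with probability at least $1-e^{-N}$, it belongs to a fixed set $\mathcal T$ of measures with bounded second moment. Given $\delta>0$, choose $\tau$ such that $\dBL(\Theta_\tau\nu,M)\le\delta$ on $\mathcal T$. We have
\[\dBL(\mu^N_s,\nu^N_s)\le\tfrac1N\sum_i\min\{2,|e^{s\A}Z^i_0|\}.\]
The right-hand side is an average of bounded i.i.d.\ variables, whose mean tends to $0$ as $s\uparrow\infty$. By~\eqref{eq:stab}, for all large $s$, we thus have $\dBL(\Theta_\tau\mu^N_s,M)\le2\delta$ with probability at least $1-Ce^{-cN}$. Applying~\eqref{eq:finite} conditionally on the configuration at time $s$, we obtain~(C) at time $s+\tau$. Bounded times are covered by~\eqref{eq:finite} directly.

\step2 Case~(a).\\
Set $\kappa_0=(2\|q\|_{L^1})^{-1}$. Apply~\eqref{eq:stab0} to two eternal solutions, and let the initial time tend to $-\infty$. The first right-hand side term vanishes by tightness, so the two solutions coincide. By invariance under time shifts, $\mathcal S$ is a singleton, and~(C) holds. Moreover, \eqref{eq:grad} gives
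\[\int_0^t\|\xi_s\|_\infty ds\le\|q\|_{L^1}\Big(\|\phi\|_\infty+2\|K\|_\infty\int_0^t\|\xi_s\|_\infty ds\Big),\qquad\xi_s=DU_{s,t}\phi,\]
which yields~(S$''$). Theorem~\ref{th:gen} applies.

\step3 Case~(b).\\
The solution $M$ of the Gibbs equation is the unique minimizer. In view of Step~1, Lemma~\ref{lem:SM} and Theorem~\ref{th:gen}, it suffices to show that $\mathcal S=\{M\}$.

The proof of~\eqref{eq:L8} also applies, with $\tau=1$, when one of the two forces is zero. Using the coupling with $\gamma$ and the convexity of the $\chi^2$ divergence, we find that the densities $d\nu/d\gamma$, $\nu\in\mathcal S$, are bounded in $L^2(\gamma)$. Hence $\Fc$ is continuous on $\mathcal S$ for the total variation. It attains its maximum on $\mathcal S$ at the value $\nu_0$ of some eternal solution $(\nu_t)_t$.

We now use the free energy inequality: for $s\le t$,
\[\Fc(\nu_t)+\frac12\int_s^t\!\!\int\Big|D\log\frac{d\nu_r}{e^{-\beta\kappa W*\nu_r}d\gamma}\Big|^2d\nu_r\,dr\le\Fc(\nu_s).\]
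It is classical for smooth $W$; see e.g.~\cite{BoDo}. It extends to Lipschitz $W$ by mollification, because the solutions converge in total variation and the left-hand side is lower semicontinuous. By maximality of $\Fc(\nu_0)$, the dissipation vanishes for almost all $r\le0$.

In the overdamped case, this is the Gibbs equation. In the kinetic case, it means that $\nu_r=\varrho_r(x)e^{-\beta|v|^2/2}$. The mean-field equation then becomes
\[\partial_r\varrho+v\cdot\big(\nabla\varrho+\beta\varrho\,(ax+\kappa\nabla W*\nu_r)\big)=0\qquad\text{for all $v$},\]
which again gives the Gibbs equation. Thus $\nu_0=M$. So $\max_{\mathcal S}\Fc=\min\Fc$, and $\mathcal S=\{M\}$.

Finally, if $W$ is positive definite, then $\Wc\ge0$. By~\eqref{eq:MN}, any solution of the Gibbs equation is then the unique minimizer, and it is nondegenerate.\qed

\section{Optimality of the factorial}\label{sec:opt}
We prove Proposition~\ref{prop:opt}. Set $J=\beta\kappa\in(0,1)$ and $\mathbf e(z)=(\cos x_1,\sin x_1)$. For $\omega\in\R^2$, define
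\[\zeta(\omega):=\langle\gamma,e^{\omega\cdot\mathbf e}\rangle,\qquad\nu_\omega:=\zeta(\omega)^{-1}e^{\omega\cdot\mathbf e}\gamma,\qquad\Psi(\omega):=\frac{|\omega|^2}{2J}-\log\zeta(\omega).\]
Since $|\mathbf e|=1$, the function $\Psi$ is uniformly convex. Let $\omega_0$ be its minimizer. The Gibbs equation reduces to $\nabla\Psi(\omega)=0$, so $\nu_{\omega_0}$ is its only solution. It is nondegenerate because $J<1$. Hence~\eqref{eq:E} holds by Corollary~\ref{cor:all}(b).

\step1 Equilibrium correlations.\\
The Hubbard--Stratonovich transformation gives $M^N=\int\nu_\omega^{\otimes N}p_N(d\omega)$ with $p_N\propto e^{-N\Psi}$. Let $G^{m,N}_\infty$ be the correlation functions of $M^N$. They are the limits of $G^{m,N}_t$ in total variation as $t\uparrow\infty$. When tested against tensor products, they give the joint cumulants under $p_N$ of the variables $\langle\nu_\omega,\phi\rangle$. Therefore
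\[N^m\langle G^{m+1,N}_\infty,\mathbf e\otimes\phi^{\otimes m}\rangle=\frac{d^m}{du^m}\bigg|_{u=0}\frac{\int\langle\nu_\omega,\mathbf e\rangle e^{Nu\langle\nu_\omega,\phi\rangle}p_N(d\omega)}{\int e^{Nu\langle\nu_\omega,\phi\rangle}p_N(d\omega)}.\]
For small real $\phi\in L^\infty$, the function $\Psi(\omega)-\langle\nu_\omega,\phi\rangle$ is uniformly convex. Its minimizer $\omega(\phi)$ is analytic in $\phi$, by the implicit function theorem. By Laplace's method with a smooth parameter, the above ratio converges to $\Lambda(u\phi)$ near $u=0$, together with all its derivatives, where
\[\Lambda(\phi):=\langle\nu_{\omega(\phi)},\mathbf e\rangle.\]
The Taylor term of degree $m$ of $\Lambda$ at $0$ thus has norm at most $C(m+1)c_{m+1}$. If $c_m^{1/m}\to0$, then $\Lambda$ extends to an entire map on the complex space $L^\infty$.

\step2 The map $\Lambda$ is not entire.\\
Define
\[f_\omega:=\frac{d\nu_{\omega_0}}{d\gamma}+J^{-1}(\omega-\omega_0)\cdot\Cov_\gamma(\mathbf e)^{-1}\big(\mathbf e-\langle\gamma,\mathbf e\rangle\big),\qquad\phi_\omega:=\zeta(\omega)e^{-\omega\cdot\mathbf e}f_\omega-1.\]
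The map $\omega\mapsto\phi_\omega\in L^\infty$ is entire on $\mathbb C^2$ and vanishes at $\omega_0$. Since $\langle\gamma,f_\omega\rangle=1$ and $\langle\gamma,\mathbf ef_\omega\rangle=\omega/J$, we have for real $\omega$,
\[\nabla_{\omega'}\langle\nu_{\omega'},\phi_\omega\rangle\big|_{\omega'=\omega}=\Cov_{\nu_\omega}(\mathbf e,\phi_\omega)=\omega/J-\langle\nu_\omega,\mathbf e\rangle=\nabla\Psi(\omega).\]
For $\omega$ near $\omega_0$, this means that $\omega(\phi_\omega)=\omega$, and so $\Lambda(\phi_\omega)=\nabla\zeta(\omega)/\zeta(\omega)$.

If $\Lambda$ were entire, then $\nabla\zeta/\zeta$ would extend to an entire function, and $\zeta$ would have no zero. The function $u\mapsto\zeta(u,0)$ has exponential type and equals $1$ at the origin. By Hadamard's theorem it would be of the form $e^{cu}$. Then $\cos x_1$ would be constant under $\gamma$, which is absurd. Hence $\limsup_mc_m^{1/m}>0$.\qed

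\end{document}
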